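\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ii}{{\rm i}}
\newcommand{\re}{{\rm e}}
\newcommand{\rd}{{\rm d}}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ea}{E_{\rm aux}}
\newcommand{\Es}{E_{\rm site}}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf Diffusive bounds on the dynamical two-point correlation
functions of the XYZ quantum spin chain at infinite temperature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
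\end{center}

\begin{abstract}
We study the two-point functions of arbitrary local operators of the
infinite XYZ chain at infinite temperature. For all non-zero couplings,
including those of the XXZ and isotropic Heisenberg chains, we prove that
every connected two-point function is $\cO(t^{-1/2}\ln t)$, uniformly in
the distance. Its squared modulus, summed over all distances, is
$\cO(t^{-1/2})$. The proof starts from a block-triangular Lax matrix with
unitary diagonal blocks. The off-diagonal block generates operator wave
packets, which we show to move ballistically. Passing such packets between
the two operators gives an approximate invariance of the correlation
function, and this implies the bounds.
\end{abstract}

\section{Introduction}
A local perturbation of an infinite quantum system in equilibrium is
expected to die out. To prove this for a given Hamiltonian, and to say how
fast it happens, is an old problem of statistical mechanics \cite{Robinson}.
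Here we consider the rate of decay for the XYZ chain,
\begin{equation}\label{ham}
 H=\sum_{j\in\mathbb Z}h_{j,j+1},\qquad
 h_{j,j+1}=\sum_{a=1}^3J_a\s_j^a\s_{j+1}^a .
\end{equation}
The $\s_j^a$ are Pauli matrices on site $j$, and the couplings are real with
$J_1J_2J_3\ne0$. For $J_1=J_2$ this is the interacting XXZ chain with
anisotropy $\Delta=J_3/J_1$. Let $\tau$ be the normalized trace, which is
the state at infinite temperature, and let
$\alpha_t(Y)=\re^{\ii Ht}Y\re^{-\ii Ht}$, both in the infinite-volume limit.
For local operators $X$ and $Y$ we set
\begin{equation}\label{corr}
 C_{XY}(m,t)=\tau\bigl(X\,\alpha_t(Y_m)\bigr)-\tau(X)\tau(Y),
\end{equation}
where $Y_m$ is the translate of $Y$ by $m$ sites.

If one coupling vanishes, the chain is equivalent to free Fermions. Then
correlation functions can be calculated explicitly \cite{Niemeijer,BJ}, and
return to equilibrium is well understood \cite{Araki}. For the interacting
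chain the expected behaviour has been inferred from numerical work and from
generalized hydrodynamics \cite{CDY,BCDF,DBD}. The longitudinal spin
correlation function of the XXZ chain is predicted to be diffusive for
$|\Delta|>1$, with height $t^{-1/2}$ and width $t^{1/2}$, and to have height
$t^{-2/3}$ at the isotropic point \cite{GV19,LZP}. For the transverse
auto-correlation function at $\Delta>1$ the law $t^{-1/2}\ln^{-2}t$ has been
proposed \cite{GV26}.

The rigorous results closest to ours concern averaged quantities. Doyon
\cite{Doyon} and Ampelogiannis and Doyon \cite{AD} proved, for general
short-range interactions, that long-time averages of connected correlation
functions vanish along almost every ray in space-time. This gives no rate
and no information on a prescribed ray inside the light cone, such as $m=0$.
For the XXZ chain the growth exponent of the second moment
$\sum_m m^2C_{\s^3\s^3}(m,t)$ has recently been determined in all regimes,
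see Takasan \cite{Takasan} and the works quoted there. For $\Delta>1$ the
moment lies between constant multiples of $t$ and $t\ln^2t$. Such estimates
rely on the conservation of the magnetization, and they do not bound the
individual values of the correlation function. We know of no earlier rate of
decay for the general two-point function \eqref{corr} at any non-zero
couplings.

Our main result, Theorem~\ref{th:main} below, states that for all local
$X,Y$ and all $t\ge2$
\begin{equation}\label{main}
 \sum_{m\in\mathbb Z}|C_{XY}(m,t)|^2\le\frac{C}{\sqrt t},\qquad
 \sup_{m\in\mathbb Z}|C_{XY}(m,t)|\le\frac{C\ln t}{\sqrt t}.
\end{equation}
Apart from the logarithm these are the bounds obeyed by a one-dimensional
heat kernel. According to the predictions just quoted, the exponent $1/2$ is
attained in both of them in the easy-axis XXZ chain.

The physical mechanism is known from the kinetic theory of integrable systems
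\cite{DBD,GHKV}: a disturbance is displaced by every quasi-particle that
crosses it, and the number of crossings fluctuates. We turn this picture
into a proof by constructing one family of moving quasi-particles directly
in the operator algebra. No Bethe eigenstates are used.

Several of our tools have been used before. The Lax equation derives from
Sutherland's \cite{Sutherland}, and the triangular Lax matrix is an instance
of fusion \cite{KRS}. Krajnik \cite{Krajnik} used this triangular form, in
the six-vertex case, to construct extended annihilation operators with a
linear time evolution. Conjugation of local operators by a monodromy matrix
appears in \cite{BJMST}, and averages of nearly orthogonal images under such
conjugations are used in \cite{Takasan}. The new steps are the transport
estimate of Theorem~\ref{th:packet} and the approximate invariance of
Proposition~\ref{prop:ward}.

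After fixing the notation in Section~\ref{sec:not}, we introduce the Lax
matrix in Section~\ref{sec:lax} and study the automorphisms that it generates
in Section~\ref{sec:aut}. Section~\ref{sec:packet} treats the motion of the
wave packets, and Section~\ref{sec:av} their averages over the spectral
parameter. These results are combined in Section~\ref{sec:decay}.
Section~\ref{sec:concl} lists some remaining questions. Two
finite-dimensional calculations are placed in the appendices.

\section{Notation and two standard estimates}\label{sec:not}
Let $\A$ be the von Neumann algebra generated by the local operators in the
representation defined by $\tau$. The $\alpha_t$ extend to trace-preserving
automorphisms of $\A$. We write $\A_S$ for the subalgebra belonging to the
sites in a set $S$, and $E_S$ for the normalized partial trace onto it.
We set $\|A\|_q=\tau(|A|^q)^{1/q}$ and denote the operator norm by $\|A\|$.
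The maps $\Pi_j=E_{\ge j}-E_{>j}$ project onto mutually orthogonal
subspaces $\cH_j$ of $L^2(\A)$. The space $\cH_j$ is spanned by the products
of Pauli matrices whose leftmost non-trivial factor is on site $j$.

We also need $3\times3$ matrices with entries in $\A$. The normalized trace
on $M_3\otimes\A$ is again called $\tau$. The sum of the diagonal entries is
denoted by $\tr$, and $\Ea=\frac13\tr$. We identify $A\in\A$ with
$1\otimes A$. Rows and columns are padded with zeros when their norms are
taken. The $\ell^2$ norm of a numerical sequence $c$ is written $|c|$.
Constants $C$ may change from line to line. They never depend on times,
lattice sites or the spectral parameter.

Two published estimates will be used. The first is the martingale inequality
of Ricard and Xu \cite{RX}. Let $d_k$ be finitely many martingale differences
with respect to the trace-preserving conditional expectations onto a monotone
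sequence of von Neumann subalgebras. Then, for $2\le q<\infty$,
\begin{equation}\label{mart}
 \Bigl\|\sum_kd_k\Bigr\|_q^2\le(q-1)\sum_k\|d_k\|_q^2 .
\end{equation}
Unless stated otherwise the subalgebras are $M_3\otimes\A_{\le k}$.

The second is the Lieb-Robinson bound \cite{LR,NSY}. There is $u>0$ such
that, for $A\in\A_{\{j,j+1\}}$ and integers $d\ge0$,
\begin{equation}\label{lr}
 \bigl\|\alpha_s(A)-E_{[j-d,j+1+d]}\,\alpha_s(A)\bigr\|
 \le C\|A\|\,\re^{u|s|-d}.
\end{equation}

We assume $J_1,J_2,J_3>0$ until the proof of Theorem~\ref{th:main}.

\section{A triangular Lax matrix}\label{sec:lax}
When the indices $a,b,c$ occur together in this section, they form a
permutation of $1,2,3$. Let $D=J_1J_2+J_2J_3+J_3J_1$. Define holomorphic
functions of a spectral parameter $\la$ near zero by
\begin{equation}\label{ode}
 z'=2\ii y_1y_2y_3,\quad y_a'=2\ii zJ_a^2y_by_c,\quad
 z(0)=\frac{\ii}{\sqrt D},\quad y_a(0)=\ii\sqrt{1+J_a^2/D}.
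\end{equation}
A prime on a function of $\la$ denotes its derivative. These equations
preserve the relations $y_a^2=z^2J_a^2-1$. Set
\begin{equation}\label{Lambda}
 \Lambda_{aa}=z^2J_bJ_c,\qquad \Lambda_{ab}=-z\sqrt{J_aJ_b}\,y_c,\qquad
 \kappa_a=-\sqrt{J_a}\,y_by_c .
\end{equation}
We define a $3\times3$ matrix $L$, a column $\xi$ and a $4\times4$ matrix
$\cL$, with entries acting on one spin, by
\begin{equation}\label{lax}
 L=\bigl(\Lambda_{ab}\,\s^a\s^b\bigr)_{a,b=1}^3,\qquad
 \xi=\bigl(\kappa_a\s^a\bigr)_{a=1}^3,\qquad
 \cL=\begin{pmatrix}L&\xi\\0&1\end{pmatrix}.
\end{equation}
Their copies on site $j$ are $L_j$, $\xi_j$ and $\cL_j$.

\begin{proposition}\label{prop:suth}
The matrix $\cL$ satisfies Sutherland's equation
\begin{equation}\label{suth}
 \ii[h_{12},\cL_1\cL_2]=\cL_1'\cL_2-\cL_1\cL_2' .
\end{equation}
\end{proposition}
\begin{proof}
Choose holomorphic $\theta_a$ with $\cosh\theta_a=zJ_a$ and
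$\sinh\theta_a=y_a$. Then $\theta_a'=2\ii J_ay_by_c$. Introduce an extra
spin $*$ and let $R_j=\exp(\frac12\sum_a\theta_a\s_*^a\s_j^a)$. We have
$R_j'=\ii A_jR_j$, where $A_j=\sum_aJ_ay_by_c\s_*^a\s_j^a$ commutes with
$R_j$. Moving $\s_*^a$ through the exponential gives
\begin{equation}\label{adj}
 R_j^{\mp1}\s_*^aR_j^{\pm1}=z^2J_bJ_c\,\s_*^a
 \mp\sum_{b\ne a}zJ_by_c\,\s_*^b\s_j^a\s_j^b-y_by_c\,\s_j^a .
\end{equation}
The same formula holds with $*$ and $j$ interchanged. Hence
\[
 R_1^{-1}h_{12}R_1-R_2h_{12}R_2^{-1}=A_1-A_2
 -\sum_{a\ne b}zJ_aJ_by_c\,\s_*^a\s_*^b(\s_1^b\s_2^a+\s_1^a\s_2^b).
\]
The last sum vanishes, as its terms are antisymmetric in $a,b$. Thus
$\ii[h_{12},R_1R_2]=R_1'R_2-R_1R_2'$.

Put $e^a=\sqrt{J_a}\,\s_*^a$ and $e^4=1$. By \eqref{adj},
$R_j^{-1}e^\mu R_j=\sum_\nu(\cL_j)_{\mu\nu}e^\nu$, and therefore
$(R_1R_2)^{-1}e^\mu R_1R_2=\sum_\nu(\cL_1\cL_2)_{\mu\nu}e^\nu$, also with
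independent parameters $\la_1,\la_2$ on the two sites. The derivations
$\ii[h_{12},\cdot\,]$ and $\partial_{\la_1}-\partial_{\la_2}$ annihilate
the $e^\mu$ and agree on $R_1R_2$ at $\la_1=\la_2$. This gives \eqref{suth}.
\end{proof}

The initial values in \eqref{ode} are chosen to make the diagonal block
unitary. The following two statements are proved in the appendices.

\begin{proposition}\label{prop:unit}
For small real $\la$ the matrices $\Lambda$ and $L$ are unitary, and no
entry of $\Lambda$ or $\kappa$ vanishes. Let
\begin{equation}\label{pv}
 \varphi=-\ii L'L^\dagger,\qquad p=\tau(\varphi),\qquad v=p'/p .
\end{equation}
Then $p(0)\ne0$, $v(0)=0$ and $v'(0)<0$.
\end{proposition}

\begin{lemma}\label{lem:contr}
Let $\Es$ be the normalized trace over the spin on which $L$ acts, and let
$W=L_1L_2$. There is $\rho\in(0,1)$ such that, for small real $\la$ and all
traceless $N\in M_3$ and $\s\in M_2$,
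\begin{align}
 \|(1-\Ea)(W^{\pm1}NW^{\mp1})\|_2&\le\rho^2\|N\|_2,\label{c1}\\
 \|(1-\Es)(L^{\pm1}\s L^{\mp1})\|_2&\le\rho\|\s\|_2.\label{c2}
\end{align}
\end{lemma}
These are bounds on maps between Hilbert spaces. They therefore persist
when $N$ and $\s$ have operator coefficients acting on other sites.

We fix a compact interval $I$ of small positive $\la$ on which these
statements hold, and $\eps\in(0,\frac12)$, such that $p\ne0$ and
$v\le-5\eps$ on $I$. The length of $I$ will be restricted once more in the
proof of Lemma~\ref{lem:planch}. From now on $\la\in I$.

\section{Conjugation by the monodromy matrix}\label{sec:aut}
\subsection{Equations of motion}
Fix a left end point $\ell$, and let $T_k=L_\ell\cdots L_k$ and
$T_{\ell-1}=1$. Define the columns
\begin{equation}\label{zeta}
 \zeta_k=T_{k-1}\xi_k,\qquad \gamma_k=T_{k-1}\eta_k,\qquad
 \eta_k=\ii[h_{k,k+1},\xi_k]-\xi_k' .
\end{equation}
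The upper blocks of $\mathcal T_k=\cL_\ell\cdots\cL_k$ are $T_k$ and
$\zeta_\ell+\dots+\zeta_k$. Summing \eqref{suth} over the bonds we obtain
\[
 \ii[H,\mathcal T_k]=
 \bigl(\cL_\ell'+\ii[h_{\ell-1,\ell},\cL_\ell]\bigr)\cL_\ell^{-1}\mathcal T_k
 +\mathcal T_{k-1}\bigl(\ii[h_{k,k+1},\cL_k]-\cL_k'\bigr).
\]
The upper left block of this equation, and the difference of the upper right
blocks for $k$ and $k-1$, read
\begin{align}
 \ii[H,T_k]&=\ii BT_k-\ii T_k\widetilde B_k &&(k\ge\ell),\label{eomT}\\
 \ii[H,\zeta_k]&=\ii B\zeta_k+\gamma_k-\gamma_{k-1}&&(k>\ell).\label{eomz}
\end{align}
Here
\[
 B=\varphi_\ell+h_{\ell-1,\ell}-L_\ell h_{\ell-1,\ell}L_\ell^\dagger,\qquad
 \widetilde B_k=L_k^\dagger\varphi_kL_k+h_{k,k+1}-L_k^\dagger h_{k,k+1}L_k
\]
are self-adjoint, act on two sites, and have normalized trace $p$. We remove
the boundary term $B$ by means of the unitary matrix $G(s)$ defined by
\begin{equation}\label{G}
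 \partial_sG(s)=-\ii G(s)\alpha_s(B),\qquad G(0)=1 .
\end{equation}
Its Dyson series shows that it is smooth in $\la$. Differentiating
$GAG^\dagger$ we find, for $A\in\A$ and $t\ge0$,
\begin{equation}\label{Gcomm}
 \|[G(t),A]\|_2\le\int_0^t\rd s\,\|[\alpha_s(B),A]\|_2 .
\end{equation}

\subsection{A family of symmetries}
Let $A\in M_3\otimes\A_{\le n}$ and $W=L_{n+1}\cdots L_{n+r}$. Then
\begin{equation}\label{tail}
 \|(1-\Ea)(W^\dagger AW)\|_2\le\rho^{r-1}\|A\|_2 .
\end{equation}
Indeed, at each stage of the conjugation the part in the range of $\Ea$
commutes with all later factors, and \eqref{c1} applies to the rest for every
two further sites. The same bound holds for $WAW^\dagger$ if
$A\in M_3\otimes\A_{\ge n}$ and $W=L_{n-r}\cdots L_{n-1}$.

\begin{proposition}\label{prop:aut}
As $\ell\to-\infty$ and $k\to+\infty$, the $L^2$ limits
\[
 U_\la X=\lim T_k^\dagger XT_k,\qquad U_\la^{-1}X=\lim T_kXT_k^\dagger
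\]
exist for all $X\in\A$. They define mutually inverse trace-preserving
automorphisms of $\A$ that commute with translations and with $\alpha_t$,
and $U_\la\A_{\ge j}\subset\A_{\ge j}$ for all $j$. If $X\in\A_{[j,n]}$ with
$\ell\le j\le n\le k$, then $X^{(k)}=\Ea(T_k^\dagger XT_k)$ lies in
$\A_{[j,k]}$ and
\begin{equation}\label{approx}
 \|T_k^\dagger XT_k-X^{(k)}\|_2+\|U_\la X-X^{(k)}\|_2\le C\rho^{k-n}\|X\|_2 .
\end{equation}
\end{proposition}
\begin{proof}
For $X\in\A_{[j,n]}$ the factors to the left of $j$ cancel. By \eqref{tail}
the first term in \eqref{approx} obeys the bound. Further conjugations fix
$X^{(k)}$ and preserve the norm of the difference. Hence the limit exists,
uniformly in $\la$, lies in $\A_{\ge j}$ and satisfies \eqref{approx}.
A bounded $L^2$ limit of trace-preserving $*$-homomorphisms is again one.
By density the map and the convergence extend to $\A$. The second limit is
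treated in the same way. The two limits are isometries of $L^2(\A)$ that are
adjoint to each other, so they are mutually inverse. They clearly commute
with translations.

Define $\widetilde G$ by \eqref{G} with $\widetilde B_k$ in place of $B$.
By \eqref{eomT}, $\alpha_t(T_k)=G^\dagger T_k\widetilde G$, so that
\[
 \alpha_t(T_k^\dagger XT_k)=
 \widetilde G^\dagger T_k^\dagger G\,\alpha_t(X)\,G^\dagger T_k\widetilde G .
\]
For fixed $t$, \eqref{Gcomm} and \eqref{lr} show that the commutators of $G$
and $\widetilde G$ with any fixed element of $\A$ tend to zero in $L^2$.
In the limit we obtain $\alpha_tU_\la=U_\la\alpha_t$.
\end{proof}

We shall work with the averages
\begin{equation}
 \K=\frac1{|I|}\int_I\rd\la\,U_\la,\qquad
 \K^*=\frac1{|I|}\int_I\rd\la\,U_\la^{-1}.
\end{equation}
They commute with $\alpha_t$ and satisfy $\tau((\K X)Y)=\tau(X\,\K^*Y)$.
The next lemma says that the iterates of $\K$ behave like translations.

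\begin{lemma}\label{lem:K}
Let $X\in\A_{[j,k]}$ and $\tau(X)=0$.
\begin{enumerate}
\item[(i)] For integers $n,r\ge0$ the $L^2$ distance of $\K^nX$ from
$\A_{[j,k+nr]}$ is at most $Cn\rho^r\|X\|_2$.
\item[(ii)] If $f$ is a polynomial and $|f|$ is the $\ell^2$ norm of its
coefficients, then $\|f(\K)X\|_4\le C|f|\,\|X\|$, with $C$ depending on $k-j$.
\end{enumerate}
The same holds for $\K^*$, with $\A_{[j-nr,k]}$ in (i).
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{approx} by induction on $n$.

For (ii) let $j=0$. Then $X$ lies in $\cH=\cH_0\oplus\dots\oplus\cH_k$, the
orthogonal complement of $L^2(\A_{>k})$ in $L^2(\A_{\ge0})$. Since $U_\la$
maps every $\A_{\ge i}$ into itself, its compression to $\cH$ is block
triangular, and the compression of a product is the product of the
compressions. For local $A\in\cH_i$, the operator $\Pi_iU_\la A$ is a limit
of unitary conjugates of $(1-\Es)(L_i^\dagger AL_i)$. By \eqref{c2} the
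diagonal blocks therefore have norm at most $\rho$.

Split each compression into its diagonal part and its strictly triangular
part, which has norm at most $2$. A product containing more than $k$ strictly
triangular factors vanishes. So the compression of any product $V$ of $r$
maps $U_\la$ has norm at most
$\sum_{i\le k}\binom ri2^i\rho^{r-i}\le C\rho^{r/2}$. Consequently
\begin{equation}\label{escape}
 |\tau(X^\dagger\,VA)|\le C\rho^{r/2}\|X\|_2\|A\|_2
 \qquad\text{for }A\in\A_{\ge0}.
\end{equation}

We now use Gordin's martingale decomposition \cite{Gordin}. Fix
$\la_1,\la_2,\ldots\in I$ and let $V_n=U_{\la_1}\cdots U_{\la_n}$. The
algebras $V_n\A_{\ge0}$ decrease with $n$. Call the conditional expectations
onto them $\mathcal E_n$. By \eqref{escape},
$\|\mathcal E_{n+r}V_nX\|_2\le C\rho^{r/2}\|X\|$. As
$\|A\|_4^2\le\|A\|_2\|A\|$, the $L^4$ norm is at most $C\rho^{r/4}\|X\|$.
Thus
\[
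 \sum_nf_nV_nX=\sum_{r\ge0}\sum_nf_n(\mathcal E_{n+r}-\mathcal E_{n+r+1})V_nX .
\]
By \eqref{mart} the inner sum has $L^4$ norm at most
$C\rho^{r/4}|f|\,\|X\|$. Summing over $r$ and averaging over the $\la_i$
proves (ii). For $\K^*$ interchange left and right, and $L$ and $L^\dagger$.
\end{proof}

\section{Ballistic wave packets}\label{sec:packet}
Let $t$ be large and $0\le s\le t$. We put the left end point outside the
light cone,
\begin{equation}\label{ell}
 \ell=-\lceil Mt\rceil,\qquad M=u+\max_I|v|+3,
\end{equation}
and consider only sites $\ell\le k\le\ell+2Mt$. Define
$T_k(s)=G(s)\alpha_s(T_k)$, and likewise $\zeta_k(s)$ and $\gamma_k(s)$.
Equations \eqref{eomT} and \eqref{eomz} become
\begin{equation}\label{cons}
 \partial_sT_k(s)=-\ii T_k(s)\alpha_s(\widetilde B_k),\qquad
 \partial_s\zeta_k(s)=\gamma_k(s)-\gamma_{k-1}(s).
\end{equation}
The second equation is a conservation law that holds for every $\la$. We
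shall see that its derivative with respect to $\la$ expresses the current in
terms of the density, up to small errors. To control these errors we need
two lemmas.

\begin{lemma}\label{lem:sum}
Let $Q\in M_3\otimes M_2\otimes M_2$, and let $Q_j$ be its copy on the sites
$j,j+1$. Then
\[
 \Bigl\|\sum_{j=\ell}^{\ell+n-1}T_{j-1}Q_jT_{j-1}^\dagger-n\tau(Q)\Bigr\|_8
 \le C\|Q\|\sqrt n .
\]
\end{lemma}
\begin{proof}
Write $Q-\tau(Q)$ as the sum of a term with vanishing trace over the second
site, a term acting trivially on the second site and with vanishing trace
over the first, and a traceless matrix $N\in M_3$. The first two terms
produce martingale differences, to which \eqref{mart} applies.

Let $\mathcal PN=\Es(LNL^\dagger)$. By \eqref{c1}, $\mathcal P^2$ has norm at
most $\rho^2$ on traceless matrices. Hence $N=\hat N-\mathcal P\hat N$ with
$\|\hat N\|\le C\|N\|$, and
\[
 T_{j-1}NT_{j-1}^\dagger=T_{j-1}\hat NT_{j-1}^\dagger-T_j\hat NT_j^\dagger
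 +T_{j-1}\bigl(L_j\hat NL_j^\dagger-\mathcal P\hat N\bigr)T_{j-1}^\dagger .
\]
The first two terms telescope, and the last is a martingale difference.
\end{proof}

\begin{lemma}\label{lem:phase}
The operators $\Phi_k=-\ii T_k'T_k^\dagger$ and
$\Psi(s)=-\ii G'(s)G(s)^\dagger$ satisfy
\begin{equation}\label{phase}
 \|\Phi_k-(k-\ell+1)p\|_8\le C\sqrt t,\qquad
 \|\Psi(s)+sp'\|_8\le C\sqrt t .
\end{equation}
\end{lemma}
\begin{proof}
Since $\Phi_k=\sum_{j=\ell}^kT_{j-1}\varphi_jT_{j-1}^\dagger$, the first
bound is a case of Lemma~\ref{lem:sum}. Let $\overline\Phi(s)$ be the mean
of $-\ii T_k'(s)T_k(s)^\dagger$ over $\ell\le k<\ell+n$, where
$n=\lceil t\rceil$. Then
\begin{equation}\label{barphi}
 \overline\Phi(s)=\Psi(s)+G(s)\alpha_s\bigl(\overline\Phi(0)\bigr)G(s)^\dagger .
\end{equation}
On the other hand, the first equation \eqref{cons} gives
\[
 \partial_s\overline\Phi(s)=-G(s)\alpha_s\Bigl(\frac1n
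 \sum_{k=\ell}^{\ell+n-1}T_k\widetilde B_k'T_k^\dagger\Bigr)G(s)^\dagger .
\]
By Lemma~\ref{lem:sum} with $Q_k=L_k\widetilde B_k'L_k^\dagger$, this is
$-p'+\cO(t^{-1/2})$ in $L^8$. Hence
$\overline\Phi(s)=\overline\Phi(0)-sp'+\cO(\sqrt t)$. By the first bound,
$\overline\Phi(0)$ is a scalar up to $\cO(\sqrt t)$. The second bound now
follows from \eqref{barphi}.
\end{proof}

Fix a smooth function $g\not\equiv0$ with $0\le g\le1$ and with support in
$(2\eps,3\eps)$.

\begin{theorem}\label{th:packet}
Uniformly for $\la\in I$ and large $t$, the wave packet
\begin{equation}
 Z(s)=\sum_kg\Bigl(\frac{k-vs}{t}\Bigr)\zeta_k(s)
\end{equation}
satisfies $\|Z(0)\|_4\le C\sqrt t$ and $\|Z(t)-Z(0)\|_4\le C$.
\end{theorem}
\begin{proof}
The entries of $\xi_k$ are traceless. The column $\eta_k$ is the sum of a
term with vanishing trace over site $k+1$ and a traceless term on site $k$.
The same is true of $\xi_k'$ and $\eta_k'$. For a numerical sequence $c$,
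\eqref{mart} therefore gives
\begin{equation}\label{sum1}
 \Bigl\|\sum_kc_k\zeta_k(s)\Bigr\|_8+\Bigl\|\sum_kc_k\gamma_k(s)\Bigr\|_8
 \le C|c| .
\end{equation}
This proves the first claim.

Set $\vartheta_k=(k-\ell)p-sp'$ and define $\hat\zeta_k$ and $\hat\gamma_k$ by
\begin{equation}\label{hat}
 \zeta_k'(s)=\ii\vartheta_k\zeta_k(s)+\hat\zeta_k(s),\qquad
 \gamma_k'(s)=\ii\vartheta_k\gamma_k(s)+\hat\gamma_k(s).
\end{equation}
Explicitly,
\[
 \hat\zeta_k(s)=\ii\bigl(\Psi(s)+sp'\bigr)\zeta_k(s)
 +G(s)\alpha_s\Bigl(\ii\bigl(\Phi_{k-1}-(k-\ell)p\bigr)T_{k-1}\xi_k
 +T_{k-1}\xi_k'\Bigr),
\]
and similarly for $\hat\gamma_k$. In the first term the prefactor does not
depend on $k$, so H\"older's inequality, \eqref{phase} and \eqref{sum1}
apply. The argument of $\alpha_s$ is a martingale difference (for
$\hat\gamma_k$ a sum of two) with $L^4$ norm $\cO(\sqrt t)$, because
$\Phi_{k-1}$ acts only on sites to the left of $k$. Thus
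\begin{equation}\label{sum2}
 \Bigl\|\sum_kc_k\hat\zeta_k(s)\Bigr\|_4
 +\Bigl\|\sum_kc_k\hat\gamma_k(s)\Bigr\|_4\le C\sqrt t\,|c| .
\end{equation}

Differentiate the conservation law in \eqref{cons} with respect to $\la$ and
insert \eqref{hat}. Using the conservation law once more, together with
$\partial_s\vartheta_k=-p'$ and $\vartheta_k-\vartheta_{k-1}=p$, we find
\begin{equation}\label{closure}
 \ii p\,(v\zeta_k+\gamma_{k-1})
 =\partial_s\hat\zeta_k-\hat\gamma_k+\hat\gamma_{k-1}.
\end{equation}
Let $c_k(s)=t^{-1}(\partial g)((k-vs)/t)$, where $\partial g$ is the
derivative of $g$. Summation by parts, Taylor's formula and \eqref{sum1}
give, in $L^4$,
\begin{align*}
 \partial_sZ&=-\sum_kc_k(v\zeta_k+\gamma_{k-1})+\cO(t^{-3/2})\\
 &=\frac\ii p\Bigl[\partial_s\sum_kc_k\hat\zeta_k
 -\sum_k(\partial_sc_k)\hat\zeta_k
 +\sum_k(c_{k+1}-c_k)\hat\gamma_k\Bigr]+\cO(t^{-3/2}).
\end{align*}
The sequences $\partial_sc_k$ and $c_{k+1}-c_k$ have $\ell^2$ norm
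$\cO(t^{-3/2})$, and $|c|=\cO(t^{-1/2})$. By \eqref{sum2} the last two sums
are $\cO(t^{-1})$, while $\sum_kc_k\hat\zeta_k=\cO(1)$. Integration over
$0\le s\le t$ completes the proof.
\end{proof}

\section{Averaging over the spectral parameter}\label{sec:av}
Write $g_k=g(k/t)$ and $Z=Z(0)=\sum_kg_k\zeta_k$. Heuristically, packets
whose spectral parameters differ by much more than $1/t$ are independent.
Averaging a bilinear expression in $Z$ over $I$ should then reduce its
relative fluctuations to $t^{-1/2}$. We prove this by means of a Bessel-type
inequality for the columns
\begin{equation}
 w_j=\sum_{k>j}g_kL_{j+1}\cdots L_{k-1}\xi_k .
\end{equation}

\begin{lemma}\label{lem:planch}
If $I$ is short enough, then for every row $F(\la)$ with entries in
$\A_{\le j}$ that is continuous in $L^2$,
\[
 \Bigl\|\int_I\rd\la\,F(\la)w_j(\la)\Bigr\|_2^2
 \le C\int_I\rd\la\,\|F(\la)\|_2^2 .
\]
\end{lemma}
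\begin{proof}
It suffices to treat one entry, say the $a$th, which we again call $F$. Let
$w^{(n)}=L_{j+1}\cdots L_{j+n}\xi_{j+n+1}$. Terms with different $n$ are
orthogonal, as one sees by taking the trace over the rightmost site. Since
$|g_k|\le1$, we have to bound $\sum_{n\ge0}\|\int_IFw^{(n)}_a\|_2^2$.

Let $S(\la,\mu)$ be the matrix with entries
$\Lambda_{ab}(\la)\overline{\Lambda_{ab}(\mu)}$, and let $\beta$ be the
vector with entries $\kappa_b(\la)\overline{\kappa_b(\mu)}$. Induction on $n$
gives $\tau\bigl(w_a^{(n)}(\la)w_b^{(n)}(\mu)^\dagger\bigr)
=\delta_{ab}(S^n\beta)_a$. The absolute row sums of $S$ are at most one. So,
for $\frac12\le r<1$,
\begin{equation}\label{abel}
 \sum_{n\ge0}r^n\Bigl\|\int_IFw_a^{(n)}\Bigr\|_2^2
 =\int_I\rd\la\int_I\rd\mu\;\tau\bigl(F(\la)F(\mu)^\dagger\bigr)
 \bigl((1-rS)^{-1}\beta\bigr)_a .
\end{equation}

At $\la=\mu$ the matrix $S$ is doubly stochastic with positive entries. If
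$I$ is short, then on $I\times I$ it has a simple eigenvalue $\omega$ near
one, and its other eigenvalues stay in a disc of radius less than one. Since
$\frac13\tr\Lambda'\Lambda^\dagger=\ii p$, first-order perturbation theory
gives
\[
 \omega(\la,\mu)=1+\ii\bigl(\Theta(\la)-\Theta(\mu)\bigr)
 +\cO\bigl((\la-\mu)^2\bigr),\qquad \Theta'=p .
\]
Put $d_r=1-r-\ii r(\Theta(\la)-\Theta(\mu))$. As $p$ is real and non-zero,
$|\la-\mu|\le C|d_r|$. For short $I$ we also have
$|1-r\omega-d_r|\le C(\la-\mu)^2\le|d_r|/2$. It follows that
\[
 \bigl((1-rS)^{-1}\beta\bigr)_a=\frac{\chi(\la,\mu)}{1-r\omega}+\cO(1)
 =\frac{\chi(\la,\la)}{d_r}+\cO(1),
\]
uniformly in $r$, with a smooth function $\chi$.

In the variable $\Theta$ the kernel $1/d_r$ is a convolution kernel whose
Fourier transform is bounded by $2\pi/r$. By Plancherel's theorem for
functions with values in a Hilbert space, \eqref{abel} is at most
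$C\int_I\|F\|_2^2$. Letting $r\to1$ proves the lemma.
\end{proof}

Let $\nu=\sum_kg_k^2$, which is of exact order $t$. For a function $F$ of
$\la$ we write
\begin{equation}
 \langle F\rangle=\frac1{|I|}\int_I\rd\la\,\frac{F(\la)}{\nu\,|\kappa(\la)|^2}.
\end{equation}

\begin{proposition}\label{prop:lln}
For large $t$ and all $X\in\A_{[-\eps t,\eps t]}$,
\begin{equation}\label{lln}
 \|\langle Z^\dagger XZ\rangle-\K X\|_2\le\frac{C\|X\|_2}{\sqrt t},\qquad
 \|\langle\tr ZZ^\dagger\rangle-1\|_2\le\frac C{\sqrt t},
\end{equation}
with $C$ independent of $X$.
\end{proposition}
\begin{proof}
Let $n=\lfloor2\eps t\rfloor$. Then $g_k=0$ for $k\le n$, and
$Z=T_n\widetilde Z$, where $\widetilde Z$ has entries in $\A_{>n}$ and
$\|\widetilde Z\|\le Ct$. By \eqref{approx}, $Z^\dagger XZ$ differs from
$X^{(n)}Z^\dagger Z$ by $\cO(t^2\rho^{\eps t})\|X\|_2$ in $L^2$. Moreover,
\[
 Z^\dagger Z=\nu|\kappa|^2+\Omega+\Omega^\dagger,\qquad
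 \Omega=\sum_{j>n}g_j\,\xi_j^\dagger L_jw_j .
\]
By \eqref{approx} the first term contributes $\K X$ to the average, up to an
exponentially small error.

The $b$th entry of $\xi^\dagger L$ is a multiple of $\s^b$. Hence
$\langle X^{(n)}\xi_j^\dagger L_jw_j\rangle$ has vanishing trace over site
$j$ and acts trivially on the sites between $n$ and $j$. These operators are
therefore orthogonal for different $j$. By Lemma~\ref{lem:planch} each has
norm at most $C\|X\|_2/\nu$, so that
$\|\langle X^{(n)}\Omega\rangle\|_2\le C\nu^{-1/2}\|X\|_2$. Since $X^{(n)}$
commutes with $\Omega^\dagger$, the remaining term is the adjoint of the
corresponding expression for $X^\dagger$. This proves the first bound.

For $Q\in M_3\otimes M_2$ let
$\Gamma_j(Q)=\tr(T_{j-1}Q_jT_{j-1}^\dagger)\in\A_{[\ell,j]}$. If $e_b$
denotes the $b$th unit column, then
\[
 \tr ZZ^\dagger=\sum_jg_j^2\,\Gamma_j(\xi\xi^\dagger)+\Omega_1+\Omega_1^\dagger,
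 \qquad\Omega_1=\sum_{j,b}g_j\,\Gamma_j(Le_b\xi^\dagger)\,(w_j)_b .
\]
We have $\tau(\Gamma_j(Q))=\tau(\tr Q)$. This equals $|\kappa|^2$ for
$Q=\xi\xi^\dagger$. It vanishes for $Q=Le_b\xi^\dagger$, since then $\tr Q$
is a multiple of $\s^b$. Expand
\[
 \Gamma_j(Q)=\tau(\tr Q)+\sum_{r=0}^{j-\ell}\Pi_{j-r}\Gamma_j(Q).
\]
By the second version of \eqref{tail}, $\Gamma_j(Q)$ lies within
$C\rho^r\|Q\|$ of $\A_{>j-r}$ in $L^2$. Thus
$\|\Pi_{j-r}\Gamma_j(Q)\|_2\le C\rho^r\|Q\|$.

Insert the expansion into the diagonal sum and into $\Omega_1$, and average.
The constant terms give $1$. For fixed $r$ the $j$th term of either sum lies
in $\cH_{j-r}$ and has norm at most $Cg_j\rho^r/\nu$, where for $\Omega_1$ we
use Lemma~\ref{lem:planch}. By orthogonality the sum over $j$ has norm at
most $C\rho^r\nu^{-1/2}$. Summation over $r$ gives the second bound.
\end{proof}

\section{Long-time decay of the two-point functions}\label{sec:decay}
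At time zero the packet is to the right of the origin, and its string of
$L$-matrices acts on an operator at the origin as $U_\la$. At time $t$ the
packet is on the left and commutes with such an operator. Comparing the two
descriptions we obtain an approximate invariance under $\K$ acting on only
one of the two operators.

\begin{proposition}\label{prop:ward}
There is $C$ such that for all large $t$, all $X\in\A_{[-\eps t,\eps t]}$ and
all $Y\in\A_{\ge-\eps t}$,
\begin{equation}\label{ward}
 \bigl|\tau\bigl((X-\K X)\,\alpha_t(Y)\bigr)\bigr|
 \le\frac C{\sqrt t}\,\|X\|_4\|Y\|_4 .
\end{equation}
\end{proposition}
\begin{proof}
Since $v\le-5\eps$, we have $Z(t)=G(t)\alpha_t(\hat Z)$, where $\hat Z$ has
entries in $\A_{\le-2\eps t}$ and $\|\hat Z\|\le Ct$. These entries commute
with $Y$. By \eqref{Gcomm}, \eqref{lr} and \eqref{ell},
\[
 \|[G(t),\alpha_t(Y)]\|_2\le\int_0^t\rd s\,\|[\alpha_{s-t}(B),Y]\|_2
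 \le Ct\,\re^{-t}\|Y\|_2 .
\]
Together with Theorem~\ref{th:packet} this gives
$\|[Z,\alpha_t(Y)]\|_2\le C\|Y\|_4$, the commutator being taken entry by
entry. The cyclicity of the trace implies that
\[
 \tau\bigl((Z^\dagger XZ-\tr(ZZ^\dagger)X)\,\alpha_t(Y)\bigr)
 =\tau\bigl(Z^\dagger X\,[Z,\alpha_t(Y)]\bigr).
\]
By H\"older's inequality the right hand side is
$\cO(\sqrt t)\|X\|_4\|Y\|_4$. Apply the average $\langle\cdot\rangle$, which
contains the factor $1/\nu=\cO(1/t)$. The claim follows from \eqref{lln} and
$\|X\alpha_t(Y)\|_2\le\|X\|_4\|Y\|_4$.
\end{proof}

\begin{theorem}\label{th:main}
Let $J_1,J_2,J_3$ be real and non-zero, and let $X,Y$ be local operators.
There is a constant $C$, depending only on the couplings and on $X$ and $Y$,
such that for all $|t|\ge2$
\begin{equation}\label{thm}
 \sum_{m\in\mathbb Z}|C_{XY}(m,t)|^2\le\frac C{\sqrt{|t|}},\qquad
 \sup_{m\in\mathbb Z}|C_{XY}(m,t)|\le\frac{C\ln|t|}{\sqrt{|t|}} .
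\end{equation}
\end{theorem}
\begin{proof}
Conjugating every second spin by a Pauli matrix reverses the signs of two
couplings and commutes with even translations. Replacing $t$ by $-t$ reverses
all three signs. Treating even and odd $m$ separately, we may thus assume
$J_a>0$. Since $C_{XY}(m,-t)=C_{YX}(-m,t)$, and since $H$ is invariant under
$j\mapsto-j$, it suffices to consider $t>0$ and $m\ge0$. We may also assume
$\tau(X)=\tau(Y)=0$.

Splitting $m$ into residue classes modulo the length of an interval
supporting $Y$, we obtain from \eqref{mart}, for finite sequences $c$,
\begin{equation}\label{Ysum}
 \Bigl\|\sum_mc_mY_m\Bigr\|_4\le C|c| .
\end{equation}
Hence the left hand sides in \eqref{thm} are bounded uniformly in $t$, and we
may take $t$ large.

Let $f$ and $\tilde f$ be polynomials of degree at most $3\sqrt t$. Apply
Lemma~\ref{lem:K}(i) with $r=\lfloor\eps\sqrt t/4\rfloor$. It shows that
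projecting $f(\K)X$ onto $\A_{[-\eps t,\eps t]}$ changes it by at most
$Ct\rho^r|f|$ in $L^2$. The projection does not increase the $L^4$ norm.
Likewise $\tilde f(\K^*)Y_m$ may be projected onto $\A_{\ge-\eps t}$,
uniformly in $m\ge0$. Proposition~\ref{prop:ward}, Lemma~\ref{lem:K}(ii) and
\eqref{Ysum} now yield
\begin{align}
 \Bigl|\tau\Bigl(\bigl[(1-\K)f(\K)X\bigr]\,
 \alpha_t\Bigl(\sum_{m\ge0}c_mY_m\Bigr)\Bigr)\Bigr|
 &\le Ct^{-1/2}|f|\,|c|,\label{w1}\\
 \Bigl|\tau\Bigl(\bigl[(1-\K)f(\K)X\bigr]\,
 \alpha_t\bigl(\tilde f(\K^*)Y_m\bigr)\Bigr)\Bigr|
 &\le Ct^{-1/2}|f|\,|\tilde f| .\label{w2}
\end{align}

Let $A_n(x)=(1+x+\dots+x^{n-1})/n$, so that $|A_n|=n^{-1/2}$. Let $N$ be the
power of two in $[\sqrt t,2\sqrt t)$. Then $1=A_N(x)+(1-x)f(x)$, where $f$
has degree less than $N$ and coefficients in $[0,1]$. By
Lemma~\ref{lem:K}(ii), \eqref{Ysum} and \eqref{w1},
\[
 \Bigl|\sum_{m\ge0}c_mC_{XY}(m,t)\Bigr|
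 \le C\bigl(N^{-1/2}+t^{-1/2}N^{1/2}\bigr)|c|\le Ct^{-1/4}|c| .
\]
This is the first bound in \eqref{thm}.

For the second bound we use $A_n-A_{2n}=\frac n2(1-x)A_n^2$, which implies
\[
 1=A_N^2+\sum_{n=1,2,4,\dots,N/2}\frac n2\,A_n\,(1-x)\,A_n(A_n+A_{2n}).
\]
Substitute $x=\K$ and apply the result to $X$ in $\tau(X\alpha_t(Y_m))$. In
each term move one factor $A_N(\K)$ or $A_n(\K)$ over to $Y_m$, where $\K$
becomes $\K^*$. By Lemma~\ref{lem:K}(ii) the first term is $\cO(1/N)$. Since
$|A_n(A_n+A_{2n})|\le2n^{-1/2}$, each of the other $\log_2N$ terms is
$\cO(t^{-1/2})$ by \eqref{w2}.
\end{proof}

\begin{corollary}
Let $J_1J_2J_3\ne0$.
\begin{enumerate}
\item[(i)] A locally perturbed state returns to equilibrium at an algebraic
rate. If $A$ and $Y$ are local and $\tau(A^\dagger A)=1$, then
$\tau(A^\dagger\alpha_t(Y_m)A)=\tau(Y)+\cO(t^{-1/2}\ln t)$ as
$t\to+\infty$, uniformly in $m$.
\item[(ii)] No local conserved density spreads subdiffusively. If
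$\sum_mC_{XY}(m,t)=\chi\ne0$ for all $t$, then there is $\delta>0$ such that
$\sum_{|m|>\delta\sqrt t}|C_{XY}(m,t)|\ge|\chi|/2$ for large $t$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i) take $X=AA^\dagger$. For (ii), the Cauchy-Schwarz inequality bounds
the sum over $|m|\le\delta\sqrt t$ by $C(2\delta+t^{-1/2})^{1/2}$.
\end{proof}

\begin{remark}
The theorem also holds for the XXZ chain in a uniform longitudinal field.
The field term commutes with $H$ and only rotates $Y$ within the
finite-dimensional algebra of its support.
\end{remark}

\section{Conclusions}\label{sec:concl}
All local two-point functions of the interacting XYZ chain at infinite
temperature obey diffusive upper bounds, with a logarithmic loss in the
pointwise estimate. One family of quasi-particles, with spectral parameters
in a short interval, suffices for this.

We have not proved matching lower bounds. We expect the logarithm, which
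comes from a sum over dyadic scales, to be removable. The faster decay
predicted at the isotropic point presumably requires bound states of all
lengths. Finite temperatures are not covered, since our use of the trace and
of the martingale inequality would have to be replaced.

\appendix
\section{Unitarity and velocity}
We prove Proposition~\ref{prop:unit}. Inserting the initial values into
\eqref{Lambda} gives
\begin{equation}\label{L0}
 \Lambda(0)=2nn^{\rm t}-1,\qquad n_a=\sqrt{J_a(J_b+J_c)/(2D)},
\end{equation}
where $n$ is a unit vector. Thus $\Lambda(0)$ is a real symmetric orthogonal
matrix. By \eqref{Lambda} no entry of $\Lambda(0)$ or $\kappa(0)$ vanishes.

Let $x=z^{-2}$, $P=J_1J_2J_3$, $e_1=\sum_aJ_a^2$ and
$e_2=\sum_{a<b}J_a^2J_b^2$. Then $x(0)=-D$,
$x'=-4\ii y_1y_2y_3/z^3\ne0$ and
\begin{equation}\label{weier}
 x'^2=16(x^3-e_1x^2+e_2x-P^2).
\end{equation}
The symmetric matrix $\Lambda$ satisfies, for every permutation $a,b,c$,
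\begin{equation}\label{curve}
 \Lambda_{aa}=J_bJ_c/x,\qquad
 \Lambda_{aa}\Lambda_{bb}-\Lambda_{ab}^2=\Lambda_{cc}.
\end{equation}
Conversely, a symmetric matrix near $\Lambda(0)$ that satisfies \eqref{curve}
is determined by $x$, and hence equals $\Lambda(\la)$ for a unique small
complex $\la$.

By Cramer's rule and Jacobi's formula for complementary minors,
$\Lambda^{-1}$ satisfies \eqref{curve} with $\tilde x=x\det\Lambda$ in place
of $x$. Therefore $\Lambda(\la)^{-1}=\Lambda(\tilde\la)$, where
$\la\mapsto\tilde\la$ is a holomorphic involution fixing zero. Expanding the
determinant we find
\begin{equation}\label{det}
 x^2\tilde x-e_2x+2P^2=-\ii Px'(\la)/2 .
\end{equation}
Squaring this and using \eqref{weier} gives
\[
 F(x,\tilde x):=(x\tilde x-e_2)^2+4P^2(x+\tilde x-e_1)=0 .
\]
We now follow Euler's proof of the addition theorem for elliptic integrals.
Equation \eqref{det} says that $\partial_{\tilde x}F=-\ii Px'(\la)$. By
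symmetry $\partial_xF=-\ii Px'(\tilde\la)$. Differentiating $F=0$ we obtain
$x'(\la)x'(\tilde\la)(1+\rd\tilde\la/\rd\la)=0$, so that $\tilde\la=-\la$.

The functions $-\overline{z(-\bar\la)}$ and $-\overline{y_a(-\bar\la)}$ also
solve \eqref{ode}. For real $\la$ it follows that
$\overline{\Lambda(\la)}=\Lambda(-\la)=\Lambda(\la)^{-1}$. Being symmetric,
$\Lambda$ is unitary. So is $L$, which is its conjugate by
${\rm diag}(\s^1,\s^2,\s^3)$.

Finally let $\psi=\ln x$. Since $\det\Lambda=x(-\la)/x(\la)$,
\[
 p(\la)=-\frac\ii3(\ln\det\Lambda)'
 =\frac\ii3\bigl(\psi'(\la)+\psi'(-\la)\bigr).
\]
Thus $p$ is even and $p(0)\ne0$. Equation \eqref{weier} implies
$\psi'''=8(x+e_2/x-4P^2/x^2)\psi'$, whence
\[
 v'(0)=\psi'''(0)/\psi'(0)=-8\bigl(D+e_2/D+4P^2/D^2\bigr)<0 .
\]

\section{The contraction estimates}
We prove Lemma~\ref{lem:contr}. By continuity it suffices to consider
$\la=0$. There $L=L^\dagger=L^{-1}$, so the two choices of sign are
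equivalent. By Pythagoras' theorem and compactness we have to show that
$\Es(L\s L)\ne0$ and $\tr(L_1L_2NL_2L_1)\ne0$ for non-zero traceless $\s$
and $N$.

The orthogonality of the columns of $\Lambda$ gives, for every $N\in M_3$,
\begin{equation}\label{one}
 \tr(LNL)=\tr N+2\sum_{b<c}\Lambda_{ab}\Lambda_{ac}(N_{bc}-N_{cb})\,\s^b\s^c,
\end{equation}
where $a$ is the index different from $b$ and $c$. Hence $N\mapsto\Ea(LNL)$
maps onto $M_2$. Its adjoint $\s\mapsto\Es(L\s L)$ is therefore injective,
which proves \eqref{c2}.

Suppose that $\tr(L_1L_2NL_2L_1)=0$. Applying \eqref{one} on site $1$ we see
that $LNL$, as a $3\times3$ matrix with entries in $M_2$, is symmetric and
has $\tr(LNL)=0$. By \eqref{one} again, $N$ is symmetric and traceless.
Then, for $i\ne k$,
\[
 (LNL)_{ik}=\s^i\Bigl[\sum_b\Lambda_{ib}\Lambda_{kb}N_{bb}
 +\sum_{b<c}N_{bc}(\Lambda_{ib}\Lambda_{kc}-\Lambda_{ic}\Lambda_{kb})
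 \s^b\s^c\Bigr]\s^k .
\]
The first sum and the three terms of the second sum multiply four linearly
independent matrices. Under the exchange of $i$ and $k$ the contribution with
$\{b,c\}=\{i,k\}$ is unchanged, and the other three change sign. Since $LNL$
is symmetric, these three vanish.

The $2\times2$ minors of the orthogonal matrix $\Lambda$ are, up to sign, its
entries, so none of them is zero. It follows that $N$ and
$\Lambda N\Lambda^{-1}$ are both diagonal. As no entry of $\Lambda$ vanishes,
$N$ is a multiple of the identity, and hence zero. This proves \eqref{c1}.

\end{document}
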